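\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\newtheorem{definition}[thm]{Definition}
\newtheorem{q}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbf{A}}
\newcommand{\Ga}{\mathbf{G}_a}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fO}{\mathfrak{O}}
\newcommand{\ep}{\epsilon}
\newcommand{\id}{\mathrm{id}}
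\newcommand{\RG}{R\Gamma}
\newcommand{\Rx}{R[\boldsymbol{x}]}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\T}{T}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\DM}{DM}

\begin{document}

\title[Automorphisms which are not stably tame]
{Polynomial automorphisms which are not stably tame in characteristic $p>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14R10, Secondary 14F42, 14F20, 19C20.}

\begin{abstract}
An automorphism of a polynomial ring is {\it stably tame} if, after adjoining variables, it becomes a composite of affine and elementary automorphisms. The Stable Tameness Conjecture predicts that this always happens.

We disprove the conjecture over every field of positive characteristic. For each prime $p$, we construct a polynomial automorphism over $\F_p$ which is not stably tame over any nonzero $\F_p$-algebra. It is not even stably a product of affine automorphisms, automorphisms of order $p$ and commutators. This answers questions of Kuroda. The obstruction comes from $K_2$ of an $\ell$-adic field. It is defined by nearby cycles at infinity, without resolution of singularities.
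\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}

Let $p$ be a prime, $R$ a nonzero commutative $\F_p$-algebra, and $\Rx=R[x_1,\ldots,x_n]$. An automorphism of $\Rx$ is {\it elementary} if it adds to one variable a polynomial in the others and fixes the others. The affine and the elementary automorphisms generate the {\it tame subgroup} $\T_n(R)$. Following Kuroda~\cite{K}, we obtain $\T_n'(R)$ (resp.\ $\T_n''(R)$) by using the automorphisms induced by $\Ga$-actions over $R$ (resp.\ the automorphisms of order $p$) in place of the elementary ones. Then
$$
\T_n(R)\subset \T_n'(R)\subset \T_n''(R)\subset \Aut_R\Rx .
$$
For $\sigma\in\Aut_R\Rx$, let $\sigma^{[r]}$ be the extension of $\sigma$ which fixes $r$ new variables. We call $\sigma$ {\it stably tame} if $\sigma^{[r]}\in\T_{n+r}(R)$ for some $r$.

\begin{problem}[Stable Tameness Conjecture, cf.~{\cite[Conjecture 6.1.8]{Essen}}]
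Is every polynomial automorphism stably tame?
\end{problem}

Over a field, all automorphisms in two variables are tame \cite{Jung,Kulk}. Nagata's automorphism in three variables is not tame. This was proved by Shestakov-Umirbaev~\cite{SU} in characteristic zero, and recently by Kuroda~\cite{K2} in characteristic $p\ge 7$. However, Smith~\cite{Smith} showed that it is stably tame, and Berson-van den Essen-Wright~\cite{BEW} proved the same for all automorphisms in two variables over a regular ring. Kuroda \cite[Question 7.3]{K} proposed two weaker forms of the conjecture in characteristic $p$, with $\T'_{n+r}(R)$ and $\T''_{n+r}(R)$ in place of $\T_{n+r}(R)$.

Our main result shows that all three statements fail.

\begin{thm}\label{thm:main}
Let $p$ be a prime, and $\ell\ge 7$ a prime different from $p$. Then there exist $n$ and $\Phi\in\Aut_{\F_p}\F_p[x_1,\ldots,x_n]$ of Jacobian one with the following property. For any nonzero commutative $\F_p$-algebra $R$, any $r\ge 0$ and any integer $j$ prime to $\ell$, the automorphism $(\Phi^j)^{[r]}$ does not belong to the subgroup of $\Aut_RR[x_1,\ldots,x_{n+r}]$ generated by the affine automorphisms, the commutators, and the automorphisms of finite order prime to $\ell$.
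\end{thm}

Since $p\ne\ell$, and since there are infinitely many choices of $\ell$, we get the following.

\begin{cor}
Let $R$ be a nonzero commutative $\F_p$-algebra, for example any field of characteristic $p$.

\noindent{\rm (i)} The Stable Tameness Conjecture is false over $R$.

\noindent{\rm (ii)} $\Phi^{[r]}\notin\T''_{n+r}(R)$ for all $r\ge0$. Hence both parts of {\rm \cite[Question 7.3]{K}} have negative answers, and so does the second part of {\rm \cite[Question 7.1]{K}} in all large dimensions.

\noindent{\rm (iii)} The group $\bigcup_n\Aut_RR[x_1,\ldots,x_n]$ has an abelian quotient of infinite exponent in which all tame automorphisms vanish.
\end{cor}

We know of no earlier counterexample over a field of positive characteristic. The construction starts from a curve of genus $\ell^2(\ell-1)$, and we give no bound for $n$. The proof has three ingredients.

\subsection*{1$^\circ$}
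Let $X$ be a smooth variety over a finite field. To an automorphism $g$ which acts trivially on the cohomology of $X$ at infinity, we attach an invariant $\ep_X(g)$. It lies in a group which receives $K_2(\Lambda)$, where $\Lambda$ is an $\ell$-adic field. For $X=\A^n$, we get a homomorphism on the whole automorphism group. The construction refines Laumon's comparison of Euler characteristics with and without supports~\cite{Laumon}. It uses unipotent nearby cycles \cite{Beilinson}, with several functions as in Sabbah~\cite{Sabbah} and Gabber-Loeser~\cite{GL}. The multiplicities of the boundary cause an ambiguity by symbols $\{a,b\}$ with $a\in\Q^*$. We choose $\Lambda$ so that its Hilbert symbol kills them.

\subsection*{2$^\circ$}
For certain hypersurfaces $X$, we show that every $\A^1$-homotopy comes from a family of automorphisms. This follows the patching method of Quillen~\cite{Quillen}, Colliot-Th\'el\`ene-Ojanguren~\cite{CTO} and Asok-Hoyois-Wendt~\cite{AHW}. It allows us to transfer the invariant of a homotopically trivial automorphism of $X$ to an automorphism of an affine space.

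\subsection*{3$^\circ$}
We realize elementary matrices, whose entries are endomorphisms of a Jacobian, by automorphisms of such a hypersurface. A relation among elementary matrices, that is, an element of $K_2$, then gives a homotopically trivial automorphism. The model is the realization of $K_2$ by handle slides in Hatcher-Wagoner~\cite{HW}. Our handles are affine modifications \cite{KZ}; see also \cite{ADWW} for this analogy.

\medskip

Sections~\ref{sect:inv}, \ref{sect:homotopy} and \ref{sect:slide} treat $1^\circ$, $2^\circ$ and $3^\circ$, respectively. Theorem~\ref{thm:main} is proved in Section~\ref{sect:proof}. The last section lists some questions.

\section*{Notation and convention}

We fix $p$ and $\ell$ as in Theorem~\ref{thm:main}. From now on, automorphisms are maps of varieties. An {\it affine bundle} is a torsor under a vector bundle.

Set
$$
\Lambda:=\Q_\ell\bigl(\mu_\ell,\ \ell^{1/\ell},\ (1+\ell)^{1/\ell}\bigr).
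$$
Its Galois group over $\Q_\ell$ is $\mu_\ell^2\rtimes(\Z/\ell\Z)^*$, so its maximal abelian subextension is $\Q_\ell(\mu_\ell)$. Hence $\Lambda$ is totally ramified of degree $\ell^2(\ell-1)$, and $\mu_\ell$ is the $\ell$-part of its group of roots of unity. Let $h:K_2(\Lambda)\to\mu_\ell$ be the $\ell$-part of the Hilbert symbol. Every element of $\Q_\ell^*$ is an $\ell$-th power in $\Lambda$, so {\it $h$ kills $\{\Q^*,\Lambda^*\}$.}

Cohomology means geometric $\ell$-adic cohomology with coefficients in $\Lambda$. Functors are derived, and derived categories are regarded as stable $\infty$-categories (e.g., via \cite{BS}). We fix a generator of $\Z_\ell(1)$.

For a field $k$, we denote by $\SH(k)$ the stable $\A^1$-homotopy category \cite{MV,V1}, by $\one$ its unit, and by $\DM(k)$ the category of motives. In $\SH(k)$, we write $X_+$ for $\Sigma^\infty X_+$.

\section{An invariant at infinity}\label{sect:inv}

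In this section, $\kappa$ is a finite field of characteristic $p$ with $Q$ elements, and $\alpha\in\Lambda^*$. Varieties are separated and geometrically integral over $\kappa$.

Let $M$ be a complex with finite-dimensional cohomology and an action of the geometric Frobenius. We denote by $M_\alpha$ its direct summand on which the eigenvalues lie in $\alpha Q^{\Z}$, regarded as an object of $\Perf(\Lambda)$. This is an exact functor, and $M(1)_\alpha=M_\alpha$. For a smooth variety $X$, we set
$$
\partial X:=\operatorname{cone}\bigl(\RG_c(X)\to\RG(X)\bigr)_\alpha .
$$
Let $N(X)$ be the group of automorphisms of $X$ acting trivially on $H^*(\partial X)$. The goal of this section is the following theorem.

\begin{thm}\label{thm:inv}
There exist an abelian group $\Pi$ and a homomorphism $K_2(\Lambda)\ni\eta\mapsto\bar\eta\in\Pi$ whose kernel is killed by $h$. There also exist elements $\ep_X(g)\in\Pi$, defined for each smooth variety $X$ and each $g\in\Aut X$ acting unipotently on $H^*(\partial X)$. They depend only on the isomorphism class of $(X,g)$, and satisfy the following.

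\noindent{\rm (i)} $\ep_X$ is a homomorphism on $N(X)$.

\noindent{\rm (ii)} Assume that $g=\prod_\nu[g_\nu,g_\nu']\in N(X)$, where $g_\nu,g_\nu'\in\Aut X$ act on each $H^i(\partial X)$ with determinant one. Let $\eta_i\in K_2(\Lambda)$ be the corresponding product of commutators of lifts, to the Steinberg group $\St(\Lambda)$, of the actions on $H^i(\partial X)$. Then $\ep_X(g)=\pm\sum_i(-1)^i\bar\eta_i$, with a universal sign.

\noindent{\rm (iii)} Let $F\in\cO(X)$ be $g$-invariant, and assume that its zero scheme $Z$ is a smooth variety of codimension one. Set $U:=X\setminus Z$. If $\ep_X(g)$, $\ep_U(g)$ and $\ep_Z(g)$ are defined, then $\ep_X(g)=\ep_U(g)+\ep_Z(g)$.
\end{thm}

\subsection{The group $\Pi$}
We call a linear form {\it positive} if all of its coefficients are positive rational numbers. Let $A_n$ be the localization of $\Lambda[t_0,\ldots,t_n]/(\sum_i t_i-1)$ at the positive linear forms in $t_0,\ldots,t_n$. The usual faces and degeneracies make $A_\bullet$ a simplicial ring with $A_0=\Lambda$. Using connective $K$-theory spectra, we define
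$$
\cE:=|K(A_\bullet)|\quad\text{and}\quad \Pi:=\pi_2\cE .
$$

\begin{lem}\label{lem:kernel}
The kernel of $K_2(\Lambda)\to\Pi$ is contained in $\{\Q^*,\Lambda^*\}$.
\end{lem}
\begin{proof}
We use the spectral sequence $E^1_{n,j}=K_j(A_n)\Rightarrow\pi_{n+j}\cE$. Since $A_n$ is obtained from a polynomial ring by inverting polynomials of degree one, the localization sequences give $K_0(A_n)=\Z$ and $K_1(A_n)=A_n^*$. They also show that $K_2(A_1)$ is generated by $K_2(\Lambda)$ and the symbols $\{m_0t_0+m_1t_1,b\}$, where $m_0,m_1\in\Q_{>0}$ and $b\in\Lambda^*$. Hence the image of $d^1$ in $K_2(\Lambda)$ is generated by the symbols $\{m_1/m_0,b\}$.

Define $A_n^\Q$ in the same way over $\Q$. The simplicial group $A_\bullet^*/(A_\bullet^\Q)^*=\Lambda^*/\Q^*$ is constant. Hence $E^2_{2,1}$ comes from the spectral sequence over $\Q$, and the image of $d^2$ comes from $K_2(\Q)$. Finally, $d^3=0$ because $E^2_{3,0}=0$.
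\end{proof}

\subsection{Deformations}
Let $\fX$ be a spectral space with an action of a discrete group $G$. Open subsets of $\fX$ are assumed to be quasi-compact. For an open $\fU$ and a $\Lambda$-algebra $A$, let $\cP_A(\fU)$ be the stable $\infty$-category of $\Perf(A)$-valued presheaves on $\fU$ which vanish on $\emptyset$ and have the Mayer-Vietoris property. Set $\cE(\fU):=|K(\cP_{A_\bullet}(\fU))|$. Evaluation at $\fX$ gives a map $\cE(\fX)\to\cE$.

\begin{lem}\label{lem:sheaf}
$\fU\mapsto\cE(\fU)$ is a sheaf of spectra.
\end{lem}
\begin{proof}
It suffices to check the Mayer-Vietoris property for $K(\cP_A(-))$. For $\fV\subset\fU$, the restriction $\cP_A(\fU)\to\cP_A(\fV)$ has the fully faithful right adjoint $M\mapsto M(-\cap\fV)$. By additivity, the fiber of the induced map on $K$-theory is the $K$-theory of the kernel. If $\fU=\fV\cup\fV'$, then restriction identifies this kernel with that of $\cP_A(\fV')\to\cP_A(\fV\cap\fV')$.
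\end{proof}

\begin{definition}\label{def:def}
Let $M\in\cP_\Lambda(\fX)$ be $G$-equivariant. A {\it deformation} of $M$ consists of the following data.

\noindent(1) A presheaf of sets $B$ on $\fX$ which is locally nonempty.

\noindent(2) For each $b\in B(\fU)^{n+1}$, a cofiber sequence
$$
\Psi_b\xrightarrow{\ s\ }\Psi_b\to M|_\fU\otimes_\Lambda A_n
$$
in $\cP_{A_n}(\fU)$, where $s$ is nilpotent on the cohomology of each value of $\Psi_b$.

\noindent These data are required to be functorial for restriction, simplicial operators and $G$.
\end{definition}

By additivity, each sequence in (2) gives a natural path from $[M|_\fU\otimes A_n]$ to $0$ in $K(\cP_{A_n}(\fU))$. After realization, we get a map from $|B(\fU)^{\bullet+1}|$ to the space of paths from $[M|_\fU]$ to $0$ in $\cE(\fU)$. The source is contractible if $B(\fU)\neq\emptyset$, and is empty otherwise. Thus, as a presheaf, it is equivalent to a covering sieve. The target is a sheaf by Lemma~\ref{lem:sheaf}. Therefore the map extends to a global path, uniquely up to a contractible choice, and hence $G$-equivariantly. Evaluating at $\fX$, we obtain a null-homotopy $\omega$ of the map
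\begin{equation}\label{eq:null}
BG\to\Omega^\infty K(\Lambda)\to\Omega^\infty\cE
\end{equation}
defined by the action of $G$ on $M(\fX)$.

Assume that $g\in G$ acts unipotently on $H^*(M(\fX))$. Let $\mathcal U$ be the category of perfect complexes over $\Lambda$ with an automorphism which is unipotent on cohomology. By d\'evissage, the functor $\Perf(\Lambda)\to\mathcal U$ given by the identity automorphism is a $K$-equivalence. So the loop in $K(\Lambda)$ defined by an object of $\mathcal U$ has a natural contraction, which is additive in cofiber sequences. The loop of $g$ in $\cE$ has this contraction, and another one given by $\omega$. We define
$$
\ep(M,g)\in\pi_2\cE=\Pi
$$
to be their difference.

\begin{lem}\label{lem:formal}
Let $G=\Z$, with generator $g$, and assume that the invariants below are defined.

\noindent{\rm (i)} Let $\pi:\fX'\to\fX$ be an equivariant spectral map, and $(B',\Psi)$ a deformation of $M$ on $\fX'$. Let $B\to\pi_*B'$ be an equivariant map, where $B$ is locally nonempty. Then the deformation $(B,\pi_*\Psi)$ gives $\ep(\pi_*M,g)=\ep(M,g)$.

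\noindent{\rm (ii)} $\ep$ is additive in cofiber sequences of deformations with the same $B$.

\noindent{\rm (iii)} If $g$ fixes an element $b$ of $B(\fX)$, then $\ep(M,g)=0$.
\end{lem}
\begin{proof}
(i) and (ii) follow from the uniqueness of the global path and the additivity of the natural contraction. For (iii), we may assume by (i) that $B=\{b\}$. Then $\omega$ is given by the single sequence $\Psi_b(\fX)\to\Psi_b(\fX)\to M(\fX)$. On the cohomology of the non-unipotent part of $\Psi_b(\fX)$, the map $s$ is both invertible and nilpotent. Hence this part is zero, and the sequence lies in $\mathcal U$. By additivity, the two contractions agree.
\end{proof}

\subsection{The boundary complex}
Let $f=(f_0,\ldots,f_n)$ be units on a smooth variety $U$, with Kummer cocycles $\chi_0,\ldots,\chi_n$. For $m\ge1$, let $\cL_f^m$ be the pullback by $f$ of the logarithmic local system on $\mathbf{G}_m^{n+1}$, truncated in degree $m$. Its fiber is $\Lambda[s_0,\ldots,s_n]/(s_0,\ldots,s_n)^m$, where each $s_i$ spans a copy of $\Lambda(1)$. Its geometric monodromy is multiplication by $\exp(\sum_i\chi_is_i)$.

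Let $\Theta$ be a functor such as $\cL\mapsto\RG(D,j_*\cL)_\alpha$, where $j:U\to Y$ is an open immersion and $D\subset Y$ is closed. It commutes with change of coefficients. Hence $\lim_m\Theta(\cL^m_f)$ is a perfect complex over $\Lambda[[s_0,\ldots,s_n]]$ with reduction $\Theta(\Lambda)$. Using the substitution $s_i\mapsto t_is$, we set
\begin{equation}\label{eq:Psi}
\Psi_f:=\Bigl(\lim_m\Theta(\cL_f^m)\Bigr)\otimes_{\Lambda[[s_0,\ldots,s_n]]}A_n[[s]].
\end{equation}
This is compatible with simplicial operators, and the cofiber of $s$ on $\Psi_f$ is $\Theta(\Lambda)\otimes A_n$. Consider the following condition.

\smallskip
\noindent$(*)$ Some product of positive linear forms in $s_0,\ldots,s_n$ kills the cohomology of $\Theta(\cL_f^m)$ for all $m$.
\smallskip

\noindent A positive linear form becomes $s$ times a unit of $A_n$. So $(*)$ implies that a power of $s$ kills the cohomology of $\Psi_f$. Since $A_n$ is regular, $\Psi_f$ is then perfect over $A_n$.

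\begin{lem}\label{lem:torsion}
Let $j:U\to Y$ be an open immersion of varieties with $U$ smooth, and let $D\subset Y\setminus U$ be closed. Assume that $f_0,\ldots,f_n\in\cO(Y)$ are invertible on $U$ and vanish on $D$. Then $(*)$ holds for $\Theta(\cL)=\RG(D,j_*\cL)_\alpha$.
\end{lem}
\begin{proof}
We work over $\bar\kappa$, and prove this without taking the $\alpha$-part. By de Jong~\cite[Theorem 4.1]{dJ}, there is an alteration $\pi:Y'\to Y$ such that $Y'$ is smooth and $\pi^{-1}(Y\setminus U)$ is a strict normal crossing divisor. Over the smooth variety $U$, the trace map makes $\Lambda$ a direct summand of $\pi_*\Lambda$. So we may assume that $Y=Y'$, by proper base change.

Let $y\in D$. The stalk of $j_*\cL^m_f$ at $y$ is the cohomology of the abelian group generated by the tame monodromies around the boundary components $\Delta$ through $y$. The monodromy around $\Delta$ is $\exp\lambda_\Delta$, where $\lambda_\Delta=\sum_i\operatorname{ord}_\Delta(f_i)s_i$, and it acts trivially on this cohomology. Hence $\sum_{\Delta\ni y}\lambda_\Delta$ kills the cohomology of the stalk. This form is positive, because each $f_i$ vanishes at $y$. Only finitely many forms occur, and the number of nonzero cohomology sheaves is bounded independently of $m$. The lemma follows.
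\end{proof}

For a smooth variety $X$, let $\fX$ be the inverse limit of the underlying spaces of the compactifications $j:X\to\bar X$. It is a spectral space on which $\Aut X$ acts. Each open subset of $\fX$ comes from an open subset $Y$ of some $\bar X$. We set
$$
M_X(Y):=\RG(Y\setminus X,j_*\Lambda)_\alpha .
$$
By proper base change, this does not change when we pass to a larger compactification. So it defines $M_X\in\cP_\Lambda(\fX)$, and $M_X(\fX)=\partial X$.

Let $B_X(Y)$ be the set of rational functions which, on some compactification, are regular on $Y$ with zero set $Y\setminus X$. Blowing up the boundary shows that $B_X$ is locally nonempty. By Lemma~\ref{lem:torsion}, the complexes (\ref{eq:Psi}) form a deformation of $M_X$. We define $\ep_X(g):=\ep(M_X,g)$.

\begin{proof}[Proof of Theorem~$\ref{thm:inv}$]
The assertion on the kernel is Lemma~\ref{lem:kernel}.

(i), (ii) Set $H:=\prod_i\mathit{GL}(H^i(\partial X))$. By additivity for the truncations of $\partial X$, the map (\ref{eq:null}) for $G=\Aut X$ factors through the map $BH\to\Omega^\infty\cE$ given by the alternating sum of the standard maps. Let $P$ be the homotopy fiber of the latter over $0$. Then $\pi_1P$ is a central extension of a subgroup of $H$ by $\Pi$. The null-homotopy $\omega$ lifts $\Aut X\to H$ to a homomorphism $\Aut X\to\pi_1P$. Its restriction to $N(X)$ is $\ep_X$, since the natural contraction is additive. This proves (i).

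In (ii), it follows that $\ep_X(g)$ is the product of the commutators of arbitrary lifts to $\pi_1P$. The given relation defines a map from a closed oriented surface to $BH$, and this product is the obstruction to lifting that map to $P$. The $i$-th component of the map factors through $B\mathit{SL}(\Lambda)^+$, where its class is $\pm\eta_i\in H_2(\mathit{SL}(\Lambda))=K_2(\Lambda)$ (cf.~\cite[\S5]{Milnor}). This proves (ii).

(iii) We work on $\fX$, and now write $j$ for the inclusion of $U$. Let $B(Y)$ be the set of functions $f$ which are regular on $Y$ with zero set $Y\setminus U$, and for which $f/F$ is a unit along $Z\cap Y$. This presheaf is locally nonempty, since we can make the boundary and the closure of $Z$ Cartier by blowing up outside $X$. By Lemma~\ref{lem:formal} (i), we can compute $\ep_U(g)$ on $\fX$, using $B$ and the middle term of the cofiber sequence
$$
\RG(Y\setminus U,e_!e^*j_*\cL)_\alpha\to\RG(Y\setminus U,j_*\cL)_\alpha\to\RG(Y\setminus X,j_*\cL)_\alpha .
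$$
Here $e:Z\cap Y\to Y\setminus U$ is the open immersion. Let $M'$ and $M''$ be the presheaves given by the first and third terms for $\cL=\Lambda$.

The third term satisfies $(*)$ for all tuples in $B\cup B_X$ by Lemma~\ref{lem:torsion}. Hence we may use $B_X$ in place of $B$ for $M''$. For a tuple in $B_X$, the local system extends over $X\cap Y$. Tensoring it with the Gysin triangle $\Lambda_Z(-1)[-2]\to\Lambda_X\to j_*\Lambda|_X$ gives a cofiber sequence of deformations
$$
M_Z[-2]\to M_X\to M'' ,
$$
where $M_Z$ is pushed forward to $\fX$. Thus $g$ is unipotent on the cohomology of $M''(\fX)$, and so on that of $M'(\fX)$. Moreover, $\ep(M'',g)=\ep_X(g)-\ep_Z(g)$.

The first term depends only on $\cL$ near $Z\cap Y$. So it is defined for all tuples in the larger presheaf $B'$ of rational functions $f$ such that $f/F$ is a unit along $Z\cap Y$. It satisfies $(*)$, since $\sum_is_i$ kills the cohomology sheaves of $e^*j_*\cL^m_f$. Now $F$ is a $g$-fixed element of $B'(\fX)$. Hence $\ep(M',g)=0$ by Lemma~\ref{lem:formal} (iii), and the assertion follows from Lemma~\ref{lem:formal} (ii).
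\end{proof}

\section{Homotopies and families of automorphisms}\label{sect:homotopy}

In this section, $k$ is an infinite field. Let $Y\subsetneq\A^N$ be closed, and let $f_1(x),\ldots,f_e(x)$ generate its ideal. Some $f_j$ may be zero. For $c\ge3$, we set
$$
F:=\sum_{i=1}^ct_iu_i+\sum_{j=1}^ef_j(x)y_j-1\quad\text{and}\quad X=X_c(Y):=\{F=0\}.
$$
Let $o\in X$ be the point with $t_3=u_3=1$ and all other coordinates zero. Put
$$
\Th(Y):=\A^N/(\A^N\setminus Y)\quad\text{and}\quad \M(Y):=\Sigma^\infty\Th(Y).
$$
The smooth hypersurface $X$ is an affine bundle over $\A^{N+c}\setminus(Y\times0)$. In the latter, the union of $(\A^N\setminus Y)\times\A^c$ and $\A^N\times\{t(o)\}$ is an $\A^1$-contractible subsheaf. Collapsing it, we get a pointed $\A^1$-equivalence
\begin{equation}\label{eq:join}
X_c(Y)\simeq\Th(Y)\wedge(\A^c\setminus0).
\end{equation}

Let $g$ be an automorphism of $\A^N$ preserving $Y$. A {\it lift} of $g$ is an automorphism of the $(x,y)$-space which covers $g$ and preserves $\sum_jf_jy_j$. We extend it by the identity on $t$ and $u$. It corresponds to $g\wedge\id$ under (\ref{eq:join}).

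A {\it family} is an automorphism $\theta(z)$ of the $(t,u,x,y)$-space over some $k[z_1,\ldots,z_r]$ which preserves $F$ and satisfies $\theta(0)=\id$. It has Jacobian one.

\begin{thm}\label{thm:homotopy}
{\rm (i)} Let $a\in\End\M(Y)$. For all large $c$, there is a morphism $X\to X$ which induces $1\oplus a$ on $X_+=\one\oplus\Sigma^{2c-1,c}\M(Y)$.

\noindent{\rm (ii)} Let $\psi$ be a lift of an automorphism which induces the identity on $\M(Y)$. For all large $c$, there exist a family $\theta$ and a morphism $\iota:X\to\A^r$ such that $\psi(v)=\theta(\iota(v))(v)$ identically on $X$.
\end{thm}

For a $k$-algebra $A$, let $\Gamma(A)$ be the set of all $\theta(b)$, where $\theta$ is a family and $b\in A^r$. This is a group acting on $X(A)$. We write $v\sim v'$ for points in the same orbit.

\begin{lem}\label{lem:patch}
{\rm (i)} Let $A\to B$ be flat, and $f\in A$ with $A/fA\simeq B/fB$. Then $\Gamma(B_f)$ is the product of the images of $\Gamma(B)$ and $\Gamma(A_f)$, and $X(A)=X(B)\times_{X(B_f)}X(A_f)$.

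\noindent{\rm (ii)} Let $A$ be a domain and $v(T)\in X(A[T])$. If $v(T)\sim v(0)$ over $A_{\mathfrak m}[T]$ for all maximal ideals $\mathfrak m$, then $v(T)\sim v(0)$ over $A[T]$.
\end{lem}
\begin{proof}
Let $\theta$ be a family and $a\ge0$. The automorphism $\theta(z+w)\theta(z)^{-1}$ and its inverse are the identity modulo $w$. Hence, for large $M$,
\begin{equation}\label{eq:dilation}
\theta(\rho^{-a}z+\rho^Mw)\,\theta(\rho^{-a}z)^{-1}
\end{equation}
is a family with parameters $z$, $\rho$, $w$.

(i) Given $\theta(f^{-a}b)\in\Gamma(B_f)$, write $b=b_0+f^{M+a}b_1$ with $b_0\in A^r$ and $b_1\in B^r$. Then evaluate (\ref{eq:dilation}) at $(b_0,f,b_1)$. The second assertion holds because $A=B\times_{B_f}A_f$.

(ii) The $\rho\in A$ such that $v(T+\rho S)\sim v(T)$ over $A[T,S]$ form an ideal. Suppose that $v(T)=\gamma(T)v(0)$ with $\gamma\in\Gamma(A_f[T])$. By (\ref{eq:dilation}), the element $\gamma(T+f^MS)\gamma(T)^{-1}$ lies in $\Gamma(A[T,S])$ for large $M$. So the ideal contains $f^M$. By assumption, it is therefore the unit ideal. Now take $\rho=1$ and $T=0$.
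\end{proof}

We use the following theorem of Colliot-Th\'el\`ene-Ojanguren \cite[Th\'eor\`eme 1.1]{CTO}. Let $\mathcal F$ be a functor from $k$-algebras to pointed sets with these properties:

\smallskip
\noindent(P1) $\mathcal F$ commutes with filtered colimits.

\noindent(P2) $\mathcal F(L[T_1,\ldots,T_n])\to\mathcal F(L(T_1,\ldots,T_n))$ has trivial kernel for all fields $L\supset k$ and all $n$.

\noindent(P3) $\ker(\mathcal F(A)\to\mathcal F(A_f))\to\ker(\mathcal F(B)\to\mathcal F(B_f))$ is surjective for $A$, $B$, $f$ as in Lemma~\ref{lem:patch} (i).
\smallskip

\noindent Then $\mathcal F(A[T])\to\mathcal F(K(T))$ has trivial kernel for each local ring $A$ of a smooth $k$-variety with function field $K$.

\begin{lem}\label{lem:lifting}
If $A$ is a smooth $k$-algebra, then $v(T)\sim v(0)$ for all $v(T)\in X(A[T])$.
\end{lem}
\begin{proof}
Write $F=\sum_ia_ib_i-1$, where $a=(t,f(x))$ and $b=(u,y)$. The following operations on a point are given by families.

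\smallskip
\noindent(a) Add $\lambda a_j$ to $b_i$, and $-\lambda a_i$ to $b_j$. Since $a$ is unimodular, these operations are transitive on the possible $b$.

\noindent(b) Add $\lambda a_j$ to $t_i$, and $-\lambda u_i$ to $b_j$, where $j\ne i$.

\noindent(c) Add $t_i\lambda$ to $x$ for a vector $\lambda$, and subtract $t_i^{-1}\sum_j(f_j(x+t_i\lambda)-f_j(x))y_j$ from $u_i$.
\smallskip

\noindent If $(t_1,t_2)$ is unimodular at $v$, then $v\sim o$. Indeed, we get $t_3=1$ by (b), then $x=0$ by (c), and we finish by (b) and (a).

We claim that $X(L[T_1,\ldots,T_n])$ is a single orbit for each field $L\supset k$. Given $v$, we can make $t_1\ne0$ by (b). This settles the case $n=0$. For $n>0$, we change variables so that $t_1$ is, up to a constant, monic in $T:=T_n$ over $A':=L[T_1,\ldots,T_{n-1}]$. For a maximal ideal $\mathfrak m$, the ring $A'_{\mathfrak m}[T]/(t_1)$ is semilocal. So we can make $t_2$ a unit in this ring by (b). Hence $v(T)\sim o\sim v(0)$ over $A'_{\mathfrak m}[T]$. The claim follows from Lemma~\ref{lem:patch} (ii) and induction.

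Now let $\mathcal F(A):=X(A)/\Gamma(A)$. Then (P1) is clear, and (P2) follows from the claim. For (P3), let $v\in X(B)$ satisfy $v=\gamma o$ over $B_f$. Write $\gamma=\gamma_1\gamma_2$ with $\gamma_1\in\Gamma(B)$ and $\gamma_2\in\Gamma(A_f)$. Then $\gamma_1^{-1}v$ and $\gamma_2o$ glue to the required point of $X(A)$. Since $\mathcal F$ is trivial on fields, $\mathcal F(A_{\mathfrak m}[T])$ is trivial for smooth $A$. We conclude by applying Lemma~\ref{lem:patch} (ii) to each component of $A$.
\end{proof}

\begin{lem}\label{lem:naive}
For a smooth $k$-algebra $A$, the set $X(A)/\Gamma(A)$ is the set of maps from $\Spec A$ to $X$ in the unpointed $\A^1$-homotopy category.
\end{lem}
\begin{proof}
Set $S(A):=X(A[\Delta^\bullet])$ and $G(A):=\Gamma(A[\Delta^\bullet])$, where $\Delta^\bullet$ is the algebraic simplex. By Lemma~\ref{lem:lifting}, $S(A)$ is a disjoint union of $G(A)$-orbits of vertices, and $\pi_0S(A)=X(A)/\Gamma(A)$. By \cite[Proposition 2.1.3]{AHW}, it suffices to prove affine Nisnevich excision. That is, for $A\to B$ \'etale with $A/fA\simeq B/fB$, we must show that $S(A)$ is the homotopy pullback $H$ of $S(B)\to S(B_f)\leftarrow S(A_f)$.

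An equivariant map to a disjoint union of homogeneous simplicial sets is a fiber bundle, so pullbacks along it are homotopy pullbacks. We apply this first to the action map $G(B_f)\times S(A_f)\to S(B_f)$. It shows that $H$ is the homotopy fiber over $1$ of the projection
$$
\{(v,v',\gamma)\in S(B)\times S(A_f)\times G(B_f)\mid v=\gamma v'\}\to G(B_f).
$$
This projection is equivariant for $G(B)\times G(A_f)$, which acts transitively on $G(B_f)$ by Lemma~\ref{lem:patch} (i). Hence $H$ is equivalent to the strict fiber over $1$, which is $S(A)$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:homotopy}$]
Since $\Th(Y)$ is compact, $\End\M(Y)$ is the colimit of the sets of pointed homotopy classes of self-maps of $\Th(Y)\wedge(\mathbf P^1)^{\wedge j}$ \cite[Theorem 5.2]{V1}. Since $\A^c\setminus0\simeq\mathbf G_m\wedge(\mathbf P^1)^{\wedge(c-1)}$, both assertions follow from (\ref{eq:join}) and Lemma~\ref{lem:naive} with $A=\cO(X)$.
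\end{proof}

\section{Elementary matrices as automorphisms}\label{sect:slide}

Let $k$ be a perfect field, and $V=\{a=0\}\subset\A^n$ a smooth, geometrically irreducible hypersurface with a rational point $o$. Then $V_+=\one\oplus\Sigma^\infty V$. Fix $m\ge2$ and finitely many triples $(i,j,\phi)$. Here $i\neq j$ lie in $\{1,\ldots,m\}$, and $\phi:V\to V$ is a morphism which induces a map of the form $1\oplus\bar\phi$ on $V_+$.

\begin{thm}\label{thm:slide}
There exist a smooth closed subvariety $Y\subsetneq\A^N$ and an isomorphism
$$
\M(Y)\simeq(\Sigma^{2e,e}\Sigma^\infty V)^{\oplus m}\oplus\mathbf T,
$$
where $e\ge0$ and $\mathbf T$ is a finite sum of spheres, with the following property. For each triple $(i,j,\phi)$, some automorphism of $\A^N$ preserving $Y$ induces the elementary matrix $e_{ij}(\bar\phi)$ on the first summand and the identity on $\mathbf T$.
\end{thm}

We call a zigzag of affine bundles and isomorphisms a {\it chain}. A chain induces an isomorphism in $\SH(k)$.

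\subsection{Affine modifications}
Let $W$ be a smooth affine $k$-scheme with a morphism to $V$. Choose a closed embedding $W\subset V\times\A^r$ over $V$, and let $J$ be the ideal of $W$ in $\A^{n+r}$. We set
$$
D(W):=\Spec\cO(\A^{n+r})[J/a].
$$
This variety is smooth. Its divisor $\{a=0\}$ is an affine bundle over $W$, with complement $(\A^n\setminus V)\times\A^r$. The function $a$ trivializes the normal bundle, so purity gives a {\it Gysin map} $D(W)_+\to\Sigma^{2,1}W_+$. Let $\widetilde D(W)$ be the fiber of $D(W)_+\to\one$. Comparing with the Gysin sequence of $V\subset\A^n$, we get a fiber sequence
\begin{equation}\label{eq:gysin}
\widetilde D(W)\to\Sigma^{2,1}W_+\to\Sigma^{2,1}V_+ .
\end{equation}

The following changes give chains compatible with the Gysin maps.

\smallskip
\noindent(I) {\it Change of the embedding.} Given two embeddings, consider the joint embedding in $V\times\A^r\times\A^{r'}$. A translation of the last factor, depending on the other coordinates, moves it into $V\times\A^r\times0$. So its modification is $D(W)\times\A^{r'}$. The same argument applies to the second embedding.

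\noindent(II) {\it Replacing $W_1\sqcup W_2$ with $W_1\sqcup(W_2\times\A^1)$.} Embed the latter as $(W_1\times0)\sqcup(W_2\times\A^1)$. Its modification is a line bundle over $D(W_1\sqcup W_2)$.
\smallskip

For $f:W\to V$, let $Y(f):=D(W\sqcup V)$, where the structure morphism is $(f,\id)$. By (\ref{eq:gysin}), the Gysin map to the first component gives
\begin{equation}\label{eq:Y(f)}
Y(f)_+\simeq\one\oplus\Sigma^{2,1}W_+ .
\end{equation}
On the second summand, the Gysin map to the component $V$ is $-f$.

\begin{lem}\label{lem:independent}
For $f,f':W\to V$, there is a chain between $Y(f)$ and $Y(f')$ which is compatible with {\rm (\ref{eq:Y(f)})}, and all of whose terms are smooth and affine.
\end{lem}
\begin{proof}
Let $W\subset\A^s$ be closed with ideal $J$, and let $b\in J$ give a nowhere vanishing section of $J/J^2$. In the blow-up of $\A^s$ along $W$, the section $b$ defines a hyperplane subbundle of the exceptional divisor. Remove this subbundle, and glue the rest to $\A^s$ along $\A^s\setminus W$. We obtain a smooth non-separated scheme $N(b)$. The remaining part of the exceptional divisor gives a Gysin map $N(b)_+\to\Sigma^{2,1}W_+$. The scheme and the map depend only on $b$ modulo $J^2$.

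Suppose that $W\subset V\times\A^r$ is an embedding over $f$. Then $N(a)$ is the union of $\A^{n+r}$ and $D(W)$ along $\{a\ne0\}$. Consider the modification with center $(W\times1)\sqcup(V\times\A^r\times0)$ in $\A^{n+r}\times\A^1_z$. It is a $\Ga$-torsor over $N(a)$, with fiber coordinates $z/a$ and $(z-1)/a$ over the two charts. By (I) and (II), this joins $Y(f)$ to $N(a)$.

Now embed $W$ in $\A^n_x\times\A^n_{x'}\times\A^r_w$ by $f$, $f'$ and a closed embedding in $\A^r$. Put $b:=a(x)$ and $b':=a(x')$. Then $Y(f)$ is joined to $N(b)$, and $Y(f')$ to $N(b')$. Choose a polynomial vector $\xi(w)$ such that $da_{x}(\xi(w))=1$ on $W$. The automorphism $x\mapsto x+b'\xi(w)$ fixes $W$ pointwise, and pulls $b$ back to $b+b'$ modulo $J^2$. Hence $N(b)\simeq N(b+b')$, and by symmetry $N(b+b')\simeq N(b')$. These isomorphisms respect the Gysin maps.

Finally, as in Danielewski's trick, we replace the non-separated term by the fiber product of the two affine $\Ga$-torsors over it.
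\end{proof}

\subsection{Handle slides}

\begin{proof}[Proof of Theorem~$\ref{thm:slide}$]
Let $W$ be the disjoint union of $m$ copies of $V$, and let $f=(f_1,\ldots,f_m):W\to V$ satisfy $f_i=\id$. Exchanging the $i$-th copy with the additional copy of $V$ is an automorphism of $W\sqcup V$ over $V$. By (I), it gives a chain from $Y(f)$ to itself. On $\Sigma^{2,1}W_+=(\Sigma^{2,1}V_+)^{\oplus m}$, this chain induces the reflection
$$
r_f:\ w_i\mapsto-w_i-\sum_{l\ne i}f_lw_l,\qquad w_l\mapsto w_l\quad(l\ne i).
$$
On (\ref{eq:Y(f)}) it induces $1\oplus r_f$, since there is no nonzero map $\one\to\Sigma^{2,1}W_+$ by Morel's connectivity theorem \cite{Morel}.

Given $(i,j,\phi)$, take $f$ and $f'$ as above which agree except that $f_j$ is the constant map $o$ and $f_j'=\phi$. Then $r_fr_{f'}$ is $w_i\mapsto w_i+(f'_j-f_j)w_j$, and $f_j'-f_j=0\oplus\bar\phi$. Fix one of the varieties $Y(f)$, and call it $Y_0$. By Lemma~\ref{lem:independent}, each required matrix is induced by a chain of smooth affine varieties from $Y_0$ to itself.

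Next, we turn chains into automorphisms. For a smooth affine $P$, let $P^\natural$ be the total space of a vector bundle stably inverse to the tangent bundle $T_P$. It is unique over $P$, up to taking products with affine spaces. An affine bundle $P'\to P$ is a vector bundle $\mathcal V$, and $T_{P'}$ is the pullback of $T_P\oplus\mathcal V$. Hence $P'^\natural$ and $P^\natural$ become isomorphic over $P$ after taking such products. Therefore, for large $s$, each of our chains gives an automorphism $g$ of $Y:=Y_0^\natural\times\A^s$ with the same class in $\SH(k)$.

Fix a stable trivialization of $T_Y$. Then $dg$ has a class in $K_1(\cO(Y))$. Replace $Y$ with $Y\times\A^{s'}$, and $g$ with $(y,v)\mapsto(g(y),B_g(y)v)$, where the matrix $B_g$ has the opposite class. So we may assume that all these classes are zero.

Embed $Y$ in $\A^{N_0}$, and extend $g$ and $g^{-1}$ to polynomial maps $g_1$ and $g_2$. The composite of
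$$
(x,x')\mapsto(x,x'+g_1(x)),\quad (x,x')\mapsto(x-g_2(x'),x'),\quad (x,x')\mapsto(x',-x),
$$
taken in this order, is an automorphism $\hat g$ of $\A^{2N_0}$ which extends $g$ on $Y\times0$. Its Jacobian matrix is a product of elementary matrices. Hence the normal bundle of $Y$ has a stable trivialization in which the action of each $\hat g$ has class zero in $K_1(\cO(Y))$. After adding coordinates, the normal bundle is trivial, and each $\hat g$ acts on it by a product of elementary matrices. Such a product is $\A^1$-homotopic to the identity. By purity, $\M(Y)$ is then a suspension of $Y_+$, on which $\hat g$ acts as $g$. The theorem follows from (\ref{eq:Y(f)}).
\end{proof}

\section{Automorphisms which are not stably tame}\label{sect:proof}

\subsection{A curve and an element of $K_2$}

\begin{lem}\label{lem:curve}
There exist $q=p^f$ with $\ell\nmid f$, and a smooth, projective, geometrically connected curve $C$ over $\F_q$ with a rational point $\infty$, whose Frobenius polynomial $P_C$ has a root $\alpha\in\Lambda$ with the following properties.

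\noindent{\rm (a)} $T\mapsto(1,\alpha,q/\alpha)$ gives $\Z_\ell[T]/((T-1)P_C)\simeq\Z_\ell\times\cO_\Lambda\times\cO_\Lambda$.

\noindent{\rm (b)} No quotient of two distinct roots of $P_C$ is a root of unity.

\noindent{\rm (c)} $\Q(\alpha)$ does not contain $\mu_\ell$.
\end{lem}
\begin{proof}
Set $g:=[\Lambda:\Q_\ell]$, and pick $\ell'\in\{2,3\}\setminus\{p\}$. Since $\ell\ge7$, there is $a_0\in\Z_\ell^*$ such that $1$, $a_0$ and $p/a_0$ are distinct modulo $\ell$. Consider the pairs $(\gamma,\gamma')\in\mathit{GSp}_{2g}(\Z_\ell)\times\mathit{GSp}_{2g}(\Z_{\ell'})$ such that

\smallskip
\noindent(1) $\gamma$ has an eigenvalue $\alpha\in\Lambda$ for which $\alpha-a_0$ is a uniformizer;

\noindent(2) the eigenvalues of $\gamma$ are distinct, and no quotient of two of them is a root of unity;

\noindent(3) $\gamma'$ has $2g$ distinct eigenvalues in $\Q_{\ell'}$.
\smallskip

\noindent Among the pairs for which $\gamma$ has multiplier $p$ modulo $\ell$, conditions (1) and (3) are open by the lemmas of Hensel and Krasner. Only finitely many roots of unity can occur in (2), so (2) is a nonempty Zariski open condition on each coset of $\mathit{Sp}_{2g}$. There is a pair with multiplier $p$ satisfying all three. Indeed, let $\gamma$ act on $\cO_\Lambda\oplus\cO_\Lambda^\vee$ by $\alpha$ and $p/\alpha$, perturb it to get (2), and take $\gamma'$ diagonal. Thus the conditions hold on its whole residue class modulo $M=(\ell\ell')^j$ for some $j\ge2$.

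The geometric monodromy of the universal curve of genus $g$ modulo $M$ is $\mathit{Sp}_{2g}(\Z/M\Z)$ \cite[\S5]{DM}. By the Chebotarev theorem \cite[Theorem 9.7.13]{KS}, for each large $q=p^f\equiv p\pmod M$, there is a curve over $\F_q$ whose Frobenius is conjugate to our pair modulo $M$. Take $f$ large with $f\equiv1$ modulo $|(\Z/M\Z)^*|$. Then $\ell\nmid f$, and $C$ has a rational point.

By (1), each of $\alpha$ and $q/\alpha$ generates $\cO_\Lambda$ over $\Z_\ell$. So $P_C$ is the product of their minimal polynomials, and (a) follows from the choice of $a_0$. Assertion (b) is (2). Finally, $\Q(\alpha)$ embeds in $\Q_{\ell'}$ by (3), which gives (c).
\end{proof}

Embed $C^\circ:=C\setminus\{\infty\}$ as a closed curve in some $\A^{N}$ over $\F_q$, where $N\ge2$. Let $P(T)\in\Z[T]$ be the monic polynomial whose roots are $q^{N-1}$ times those of $(T-1)P_C$. Set
$$
\fo:=\Z[T]/(P),\qquad\beta:=q^{N-1}\alpha,\qquad\beta':=q^{N}/\alpha .
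$$
For $\xi\in K_2(\fo)$, let $\xi_\beta,\xi_{\beta'}\in K_2(\Lambda)$ be its images under $T\mapsto\beta$ and $T\mapsto\beta'$.

\begin{lem}\label{lem:K2}
There exists $\xi\in K_2(\fo)$ such that $h(\xi_\beta)\ne1$ and $h(\xi_{\beta'})=1$.
\end{lem}
\begin{proof}
The field $L:=\Q(\alpha)$ is a factor of $\fo\otimes\Q$. Let $\lambda$ be its place given by $L\subset\Lambda$, so that $L_\lambda=\Lambda$. Moore's theorem \cite[Theorem 16.1]{Milnor} says that the Hilbert symbols at the non-complex places give an exact sequence
$$
K_2(L)\to\bigoplus_v\mu(L_v)\to\mu(L)\to1 .
$$
By (c), there is an element of $K_2(L)$ whose symbol has order $\ell$ at $\lambda$ and is trivial at all other places. Its tame symbols vanish, so it comes from $K_2(\cO_L)$. Let $\fO$ be the normalization of $\fo$. We extend our element by zero to $\xi'\in K_2(\fO)$. By (a), $\beta$ and $\beta'$ define different primes of $\fO$. Hence $\xi'$ has the required symbols.

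By (a), the index $c$ of $\fo$ in $\fO$ is prime to $\ell$. Put $I:=c\fO$. A power of $c$ kills $K_2(\fO/I)$. By Geller-Weibel~\cite{GW}, the cokernel of $K_2(\fo,I)\to K_2(\fO,I)$ embeds in $\Omega_{\fO/\fo}\otimes I/I^2$, so it is killed by $c$. Thus $c^j\xi'$ comes from $K_2(\fo)$ for large $j$.
\end{proof}

\subsection{An automorphism of a hypersurface}
Let $k$ be the union of the finite extensions of $\F_q$ of degree prime to $\ell$. This is an infinite perfect field of cohomological dimension one. The $q$-th power Frobenius morphism of $\A^N$ induces $\varphi\in\End\M(C^\circ)$ in $\SH(k)$. Its characteristic polynomial on cohomology is $P$. Let $\mathfrak s$ be the localization of $\Z[T]$ at $1+P\Z[T]$.

\begin{lem}
$T\mapsto\varphi$ defines a ring homomorphism $\mathfrak s\to\End\M(C^\circ)$.
\end{lem}
\begin{proof}
The motive of $\M(C^\circ)$ is a twist and shift of $M(C^\circ)=\Z\oplus J$, where $J$ is the Jacobian of $C$ \cite[Theorem 3.4.2]{V2}. By cancellation \cite{V3}, its endomorphisms in $\DM(k)$ are triangular matrices, with diagonal entries in $\Z$ and $\End J$ and with third entry in $J(k)$. The diagonal entries are determined by the action on cohomology. Hence $P(\varphi)^2=0$ in $\DM(k)$, and every element of $1+P\Z[T]$ acts invertibly there. Over a perfect field of finite $2$-cohomological dimension, the functor $\SH(k)\to\DM(k)$ is conservative on compact objects, by Bachmann \cite[Theorem 16]{Bachmann}. The lemma follows.
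\end{proof}

Since $P$ lies in the Jacobson radical of $\mathfrak s$, the map $K_2(\mathfrak s)\to K_2(\fo)$ is surjective. So the element $\xi$ of Lemma~\ref{lem:K2} is the image of a Steinberg word
$$
\prod_\nu x_{i_\nu j_\nu}(a_\nu),\quad\text{where}\quad a_\nu\in\mathfrak s\quad\text{and}\quad\prod_\nu e_{i_\nu j_\nu}(a_\nu)=1\ \text{ in }\mathit{GL}_m(\mathfrak s),
$$
for some $m\ge3$. For each $\nu$, pick an index $l_\nu\ne i_\nu,j_\nu$.

By Theorem~\ref{thm:homotopy} (i), the $a_\nu$ are induced by morphisms of the hypersurface $V:=X_c(C^\circ)$ to itself, for large $c$. Theorem~\ref{thm:slide} then gives a closed subvariety $Y$ of an affine space, and automorphisms $g_\nu$ and $g_\nu'$ preserving $Y$ which induce $e_{i_\nu l_\nu}(a_\nu)$ and $e_{l_\nu j_\nu}(1)$.

Let $f$ be a row of generators of the ideal of $Y$. To form $X_c(Y)$, we use the row $(f,0)$ of twice the length. Then every automorphism $g$ preserving $Y$ has a lift. Indeed, elementary operations carry $(f,0)$ to $(f,f\circ g)$, then to $(0,f\circ g)$, and then to $(f\circ g,0)$; we apply the inverse matrix to $y$. We choose lifts, denote them again by $g_\nu$ and $g_\nu'$, and set
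$$
\psi:=\prod_\nu[g_\nu,g_\nu'].
$$
It has Jacobian one, and it induces the identity on $\M(Y)$. By Theorem~\ref{thm:homotopy} (ii), for a suitable $X:=X_{c'}(Y)=\{F=0\}\subset\A^n$, we have
\begin{equation}\label{eq:psi}
\psi(v)=\theta(\iota(v))(v)\quad\text{on }X .
\end{equation}
Here $\theta$ is a family with $r\ge1$ parameters, and we extend $\iota$ to a morphism $\A^n\to\A^r$.

\subsection{Passage to an affine space}
Let $\chi$ be an automorphism of $\A^n_v\times\A^r_w$ of Jacobian one which preserves $F$ and fixes $X\times0$ pointwise. Then $\chi$ preserves the ideal $(F,w)$, and hence the polynomial ring $k[v,w/F]$. In other words, the conjugate of $\chi$ by $(v,w)\mapsto(v,F(v)w)$ is an automorphism $\chi^\sharp$ of $\A^{n+r}$. It has Jacobian one and preserves $F$. On $X\times\A^r$, it has the form
$$
(v,w)\mapsto(v,A(v)w+b(v)),
$$
where $A$ is the action of $\chi$ on the normal bundle of $X\times0$ in $X\times\A^r$.

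Along $X\times0$, the differential of $\chi$ is the identity on $T_X$ and on the normal bundle of $\{F=0\}$. So $A$ has the same class in $K_1(\cO(X))$ as the Jacobian matrix of $\chi$. This class is trivial, since $K_1(k[v,w])=k^*$. After increasing $r$, the matrix $A$ is therefore a product of elementary matrices. Thus:

\smallskip
\noindent$(\dagger)$ $\chi^\sharp|_{X\times\A^r}$ is a product of automorphisms of order $p$ over $X$.
\smallskip

Define $\chi_1(v,w):=(\theta(w)(v),w)$ and $\tau(v,w):=(v,w+\iota(v))$, and set
$$
\chi_2:=\tau^{-1}\chi_1^{-1}(\psi\times\id)\tau .
$$
Both $\chi_1$ and $\chi_2$ satisfy the assumptions on $\chi$; for $\chi_2$, this is (\ref{eq:psi}). Taking $r$ so large that $(\dagger)$ holds for both, we define
$$
\Xi:=\chi_1(\chi_1^\sharp)^{-1}\chi_2(\chi_2^\sharp)^{-1}\in\Aut\A^{n+r}.
$$
The finitely many varieties and morphisms used so far are defined over a finite field $\kappa_0$ with $\F_q\subset\kappa_0\subset k$. Its degree $d_0$ over $\F_p$ is prime to $\ell$.

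\begin{prop}\label{prop:value}
There exists $\eta\in K_2(\Lambda)$ with $h(\eta)\ne1$ which has the following property. Let $\kappa=\F_{q^j}$ contain $\kappa_0$, and form the invariants of Theorem~$\ref{thm:inv}$ over $\kappa$ with $\alpha^j$ in place of $\alpha$. Then $\ep$ is a homomorphism on the whole automorphism group of each affine space, and
$$
p\,\ep(\Xi'\times\id_{\A^s})=p\,\bar\eta
$$
holds for all $s\ge0$ and all Galois conjugates $\Xi'$ of $\Xi$ over $\F_p$.
\end{prop}
\begin{proof}
Since $\alpha$ has weight one, $\alpha^j$ is not a power of $q^j$. Hence the boundary complex of an affine space is zero, and the first assertion follows from Theorem~\ref{thm:inv} (i).

Set $Z:=X\times\A^{r+s}$ and $U:=\A^{n+r+s}\setminus Z$. We omit the factors $\id$. The automorphisms $\chi_i$, $\chi_i^\sharp$ and $\tau$, and those in $(\dagger)$, act trivially on $H^*(Z)=H^*(X)$. Hence so does $\psi$. By duality, they all act trivially on $H_c^*(Z)$. By the Gysin sequence, $\chi_i$ and $\chi_i^\sharp$ act trivially on $H^*(U)$ and $H^*_c(U)$.

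We compute $\partial Z$. By (\ref{eq:join}) and Theorem~\ref{thm:slide}, $H^*(Z)$ is the sum of Tate classes and of a Tate twist of $H^1(C)^{\oplus m}$, placed in a single degree $d$. This identification is given by Gysin maps over $\kappa_0$, so it respects Frobenius. By Lemma~\ref{lem:curve} (b) and weights, the $\alpha^j$-part of $H^*(Z)$ consists of the $m$ eigenlines on which $\varphi=\beta$. The $\alpha^j$-part of $H_c^*(Z)$ is dual to the $m$ eigenlines on which $\varphi=\beta'$. Since $d\le\dim X<\dim Z$, the complex $\partial Z$ has exactly these two cohomology groups, in degrees $d$ and $2\dim Z-d-1$. In particular, all the automorphisms in the previous paragraph lie in $N(Z)$.

On the second group, $g_\nu$ acts by $e_{i_\nu l_\nu}(a_\nu(\beta'))$. On the first, it acts by the inverse transpose of $e_{i_\nu l_\nu}(a_\nu(\beta))$. The analogous statements hold for $g'_\nu$. The inverse transpose induces the identity on $K_2(\Lambda)$, since $\{a^{-1},b^{-1}\}=\{a,b\}$. Hence Theorem~\ref{thm:inv} (ii) gives
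$$
\ep_Z(\psi)=\bar\eta,\quad\text{where}\quad\eta:=\pm(-1)^d(\xi_\beta-\xi_{\beta'}).
$$
We have $h(\eta)\ne1$ by Lemma~\ref{lem:K2}.

The restrictions of $\chi_i$ and $\chi_i^\sharp$ to $U$ are conjugate. So Theorem~\ref{thm:inv} (iii) gives
$$
\ep(\chi_i)-\ep(\chi_i^\sharp)=\ep_Z(\chi_i)-\ep_Z(\chi_i^\sharp).
$$
The last term is killed by $p$ because of $(\dagger)$. Therefore
$$
p\,\ep(\Xi)=p\,\ep_Z(\chi_1)+p\,\ep_Z(\chi_2)=p\,\ep_Z(\psi)=p\,\bar\eta .
$$

A Galois conjugate of $\Xi$ is constructed from the conjugate varieties and morphisms. These have the same cohomology, with the same Frobenius eigenvalues and the same matrices. So the same computation applies to it, with the same $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:main}$]
Let $\Phi$ be the Weil restriction of $\Xi$ from $\kappa_0$ to $\F_p$. Over $\kappa_0$, it is linearly conjugate to the direct product of the $d_0$ Galois conjugates of $\Xi$. So it has Jacobian one. By Proposition~\ref{prop:value},
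\begin{equation}\label{eq:final}
p\,\ep(\Phi\times\id_{\A^s})=pd_0\,\bar\eta
\end{equation}
holds over every finite field $\kappa\supset\kappa_0$ and for every $s\ge0$.

Suppose that, over some $R$ and for some $j$ prime to $\ell$, the automorphism $\Phi^j\times\id_{\A^s}$ is a product of affine automorphisms, commutators and elements of finite order prime to $\ell$. This is expressed by finitely many polynomial identities, so we may assume that $R$ is finitely generated over $\F_p$. Reducing modulo a maximal ideal and enlarging the residue field, we may assume that $R=\kappa\supset\kappa_0$ is a finite field.

An affine automorphism over $\kappa$ is a product of elements of order $p$ and one diagonal matrix $\operatorname{diag}(c,1,\ldots,1)$. So, modulo commutators, $\Phi^j\times\id$ is a product of one such matrix and elements of finite order prime to $\ell$. Taking Jacobians, we see that the order of $c$ is also prime to $\ell$. Hence some integer $e$ prime to $\ell$ kills $\ep(\Phi\times\id)$. By (\ref{eq:final}), we get $epd_0\,\bar\eta=0$, and so $h(\eta)^{epd_0}=1$ by Theorem~\ref{thm:inv}. This is impossible, since $h(\eta)$ has order $\ell$ and $\ell\nmid epd_0$.
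\end{proof}

\section{Questions}

\subsection{}
Our proof uses compactness and patching arguments which give no useful bound for the number of variables.

\begin{q}
What is the least $n$ for which $\bar\F_p[x_1,\ldots,x_n]$ has an automorphism which is not stably tame? Can $n$ be three?
\end{q}

\subsection{}
The Hilbert symbol $h$ does not detect elements of order $p$. Hence our method does not separate $\T_n'$ from $\T_n''$. The following is a stable form of the first part of \cite[Question 7.1]{K}.

\begin{q}
Let $k$ be a field of characteristic $p$, and let $\sigma\in\Aut_kk[x_1,\ldots,x_n]$ have order $p$. Does $\sigma^{[r]}$ belong to $\T'_{n+r}(k)$ for some $r$?
\end{q}

\subsection{}
Our obstructions come from $K_2$ of number fields, which is a torsion group.

\begin{q}
Does every polynomial automorphism over $\bar\F_p$ have a positive power which is stably tame?
\end{q}

\begin{thebibliography}{99}

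\bibitem{ADWW}
A. Asok, A. Dubouloz, M. Wendt and T. Wittich, On biregular cancellation: reconsidering the theorem economy, arXiv:2612.13509.

\bibitem{AHW}
A. Asok, M. Hoyois and M. Wendt, Affine representability results in $\mathbb A^1$-homotopy theory II: principal bundles and homogeneous spaces, Geom. Topol. {\bf 22} (2018), 1181--1225.

\bibitem{Bachmann}
T. Bachmann, On the conservativity of the functor assigning to a motivic spectrum its motive, Duke Math. J. {\bf 167} (2018), 1525--1571.

\bibitem{Beilinson}
A. Beilinson, How to glue perverse sheaves, in {\it $K$-theory, arithmetic and geometry}, Lecture Notes in Math., 1289, Springer, 1987, 42--51.

\bibitem{BEW}
J. Berson, A. van den Essen and D. Wright, Stable tameness of two-dimensional polynomial automorphisms over a regular ring, Adv. Math. {\bf 230} (2012), 2176--2197.

\bibitem{BS}
B. Bhatt and P. Scholze, The pro-\'etale topology for schemes, Ast\'erisque {\bf 369} (2015), 99--201.

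\bibitem{CTO}
J.-L. Colliot-Th\'el\`ene and M. Ojanguren, Espaces principaux homog\`enes localement triviaux, Publ. Math. IH\'ES {\bf 75} (1992), 97--122.

\bibitem{DM}
P. Deligne and D. Mumford, The irreducibility of the space of curves of given genus, Publ. Math. IH\'ES {\bf 36} (1969), 75--109.

\bibitem{Essen}
A. van den Essen, {\it Polynomial automorphisms and the Jacobian conjecture}, Progress in Mathematics, 190, Birkh\"auser, 2000.

\bibitem{GL}
O. Gabber and F. Loeser, Faisceaux pervers $\ell$-adiques sur un tore, Duke Math. J. {\bf 83} (1996), 501--606.

\bibitem{GW}
S. Geller and C. Weibel, $K_1(A,B,I)$, J. Reine Angew. Math. {\bf 342} (1983), 12--34.

\bibitem{HW}
A. Hatcher and J. Wagoner, {\it Pseudo-isotopies of compact manifolds}, Ast\'erisque {\bf 6} (1973).

\bibitem{dJ}
A. J. de Jong, Smoothness, semi-stability and alterations, Publ. Math. IH\'ES {\bf 83} (1996), 51--93.

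\bibitem{Jung}
H. Jung, \"Uber ganze birationale Transformationen der Ebene, J. Reine Angew. Math. {\bf 184} (1942), 161--174.

\bibitem{KZ}
S. Kaliman and M. Zaidenberg, Affine modifications and affine hypersurfaces with a very transitive automorphism group, Transform. Groups {\bf 4} (1999), 53--95.

\bibitem{KS}
N. Katz and P. Sarnak, {\it Random matrices, Frobenius eigenvalues, and monodromy}, Amer. Math. Soc. Colloq. Publ., 45, 1999.

\bibitem{Kulk}
W. van der Kulk, On polynomial rings in two variables, Nieuw Arch. Wisk. (3) {\bf 1} (1953), 33--41.

\bibitem{K}
S. Kuroda, On exponentiality of automorphisms of $\A^n$ of order $p$ in characteristic $p>0$, arXiv:2408.02204.

\bibitem{K2}
S. Kuroda, Nagata's conjecture on a polynomial automorphism in positive characteristic, arXiv:2609.14611.

\bibitem{Laumon}
G. Laumon, Comparaison de caract\'eristiques d'Euler-Poincar\'e en cohomologie $\ell$-adique, C. R. Acad. Sci. Paris S\'er. I {\bf 292} (1981), 209--212.

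\bibitem{Milnor}
J. Milnor, {\it Introduction to algebraic $K$-theory}, Ann. of Math. Studies, 72, Princeton Univ. Press, 1971.

\bibitem{Morel}
F. Morel, The stable $\mathbb A^1$-connectivity theorems, $K$-Theory {\bf 35} (2005), 1--68.

\bibitem{MV}
F. Morel and V. Voevodsky, $\A^1$-homotopy theory of schemes, Publ. Math. IH\'ES {\bf 90} (1999), 45--143.

\bibitem{Quillen}
D. Quillen, Projective modules over polynomial rings, Invent. Math. {\bf 36} (1976), 167--171.

\bibitem{Sabbah}
C. Sabbah, Modules d'Alexander et $\mathcal D$-modules, Duke Math. J. {\bf 60} (1990), 729--814.

\bibitem{SU}
I. Shestakov and U. Umirbaev, The tame and the wild automorphisms of polynomial rings in three variables, J. Amer. Math. Soc. {\bf 17} (2004), 197--227.

\bibitem{Smith}
M. K. Smith, Stably tame automorphisms, J. Pure Appl. Algebra {\bf 58} (1989), 209--212.

\bibitem{V1}
V. Voevodsky, $\A^1$-homotopy theory, Doc. Math., Extra Vol. ICM I (1998), 579--604.

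\bibitem{V2}
V. Voevodsky, Triangulated categories of motives over a field, in {\it Cycles, transfers, and motivic homology theories}, Ann. of Math. Studies, 143, Princeton Univ. Press, 2000, 188--238.

\bibitem{V3}
V. Voevodsky, Cancellation theorem, Doc. Math., Extra Vol. Suslin (2010), 671--685.

\end{thebibliography}
\end{document}
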